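\documentclass{amsart}
\usepackage[utf8]{inputenc}
\usepackage[margin=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\DeclareMathOperator{\Li}{Li}
\DeclareMathOperator{\Tor}{Tor}
\DeclareMathOperator{\Harr}{Harr}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\trdeg}{trdeg}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\db}{\bar\partial}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{question}[theorem]{Question}
\newtheorem{corollary}[theorem]{Corollary}

\title[On the Koszul property of rational Milnor $K$-theory]{On the Koszul property of rational Milnor $K$-theory\\ and syzygies of Steinberg relations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

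\begin{abstract}
We prove that the rational Milnor ring of a field of characteristic zero is never Koszul if the field has transcendence degree at least three. For finitely generated and for algebraically closed fields, transcendence degree two suffices. We also show that over $\C$ the Steinberg relations have new syzygies in every weight $n\geq 4$.
\end{abstract}

\maketitle

\section{Introduction}\label{SecIntro}

The Milnor ring of a field $F$ is defined by generators in weight one and relations in weight two. With rational coefficients it is the following quotient of the exterior algebra of $V=F^\times\otimes\Q$:
\[
K^M_\bullet(F)_\Q=\Lambda^\bullet V\big/\bigl(s(f) : f\in F\smallsetminus\{0,1\}\bigr),\qquad s(f)=f\wedge(1-f).
\]
The elements $s(f)$ are called Steinberg relations. A connected graded algebra $A$ over a field $k$ is called Koszul if $\Tor_i^A(k,k)$ is concentrated in weight $i$ for every $i$, see \cite{PP}.

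There are several reasons to expect Milnor rings to be Koszul. Positselski and Vishik \cite{PV} used the Koszul property of $K^M_\bullet(F)/\ell$ as a hypothesis in their approach to the Bloch--Kato conjecture, and Positselski \cite{Pos14} proved it for local and global fields. In positive characteristic, the Koszul property of $K^M_\bullet(F)_\Q$ follows from Beilinson's conjectures on mixed Tate motives, see \cite{Pos11}. For number fields it holds because $K_n^M(F)$ is torsion for $n\geq 2$ \cite{Gar,BT}. Finally, Galatius, Kupers and Randal-Williams \cite{GKRW} showed that the first obstruction to the Koszul property of $K^M_\bullet(F)_\Q$ controls a part of the unstable homology of $\GL_n(F)$.

\begin{question}\label{QuestionKoszul}
Is the algebra $K^M_\bullet(F)_\Q$ Koszul for every field $F$?
\end{question}

We know of no earlier counterexample. We show that in characteristic zero the answer is negative for all fields that are not too small. Transcendence degrees are always taken over $\Q$.

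\begin{theorem}\label{TheoremMain}
Let $F$ be a field of characteristic zero. The algebra $K^M_\bullet(F)_\Q$ is not Koszul in each of the following cases:
\begin{enumerate}
\item[(a)] $\trdeg F\geq 3$;
\item[(b)] $\trdeg F=2$, and $F$ is finitely generated or algebraically closed.
\end{enumerate}
\end{theorem}

Thus $\C$, $\mathbb{R}$, $\Q_p$ and $\Q(x,y)$ are counterexamples. The proof uses Hodge theory, and it says nothing about finite coefficients or about positive characteristic.

Here is the obstruction for $\Q(x,y)$. Put $P=(1-x)^2(1-y)^2/(xy)$. For every $N\geq 1$ we have the following identity in $\Lambda^4V$:
\[
x\wedge y\wedge s(P^N)+2N\,(1-P^N)\wedge\bigl(x\wedge s(y)-y\wedge s(x)\bigr)=0.
\]
If the Milnor ring were Koszul, this identity would follow from identities of the same kind in $\Lambda^2V$ and $\Lambda^3V$, together with $s(f)\wedge s(g)=s(g)\wedge s(f)$. For suitable $N$ it does not.

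There are similar identities in all weights. Denote by $T_n(F)$ the weight $n$ part of $\Tor_3^A(\Q,\Q)$ for $A=K^M_\bullet(F)_\Q$. If $A$ is Koszul, then $T_n(F)=0$ for $n\geq 4$.

\begin{theorem}\label{TheoremTor}
Let $F$ be a field of characteristic zero and let $n\geq 4$.
\begin{enumerate}
\item[(a)] Suppose that $F$ is algebraically closed, or purely transcendental over an algebraic extension of $\Q$. If $\trdeg F\geq n-2$, then $T_n(F)\neq 0$.
\item[(b)] If $\trdeg F\geq n-1$, then $T_n(F)\neq 0$ or $T_{n+1}(F)\neq 0$.
\end{enumerate}
\end{theorem}

In \S\ref{SecSyzygies} we attach a cohomology class to each syzygy of Steinberg relations. In \S\ref{SecProof} we construct a syzygy for every root of unity, show by averaging that some of these syzygies are indecomposable, and deduce Theorem~\ref{TheoremTor}. In \S\ref{SecEnd} we finish the proof of Theorem~\ref{TheoremMain} and give an application to general linear groups.

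\section{Syzygies and their cohomology classes}\label{SecSyzygies}

Write $\Lambda=\Lambda^\bullet V$, and let $B$ be the $\Q$-vector space with basis $[f]$, $f\in F\smallsetminus\{0,1\}$, placed in weight two. The module of \emph{syzygies} $Z(F)=\bigoplus_n Z_n(F)$ is the kernel of the map of graded $\Lambda$-modules
\[
\mu\colon\Lambda\otimes B\longrightarrow\Lambda,\qquad \lambda\otimes[f]\longmapsto\lambda\wedge s(f).
\]
We call a syzygy \emph{trivial} if it lies in the submodule generated by the elements $s(f)\otimes[g]-s(g)\otimes[f]$. The following fact about quadratic algebras is standard; we include a proof.

\begin{lemma}\label{LemmaTor}
If $n\geq 4$ and $T_n(F)=0$, then $Z_n(F)$ is spanned by $V\cdot Z_{n-1}(F)$ and trivial syzygies.
\end{lemma}

\begin{proof}
Let $R\subset\Lambda^2V$ be the span of the elements $s(f)$, and put $Z'=\ker(\Lambda\otimes R\to\Lambda)$. The map $Z(F)\to Z'$ is surjective with kernel $\Lambda\cdot Z_2(F)$. So it suffices to prove the corresponding statement for~$Z'$.

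Let $E$ be the tensor algebra of $V$ and $Q\subset V\otimes V$ the preimage of $R$. Let $I\subset E$ be the ideal generated by $Q$, so that $A=E/I$. Define $M$ by the exact sequence of $E$-bimodules
\[
0\longrightarrow M\longrightarrow E\otimes Q\otimes E\longrightarrow I\longrightarrow 0.
\]
The ideal $I$ is free as a right $E$-module, and $I/IV\subset A\otimes V$. Hence $M/MV=\ker(E\otimes Q\to A\otimes V)$. Let $M_0\subset M$ be the span of the elements
\[
aqw\otimes q'\otimes 1-a\otimes q\otimes wq'\qquad (a,w\in E,\quad q,q'\in Q).
\]
Its image in $E\otimes Q$ is $I\otimes Q$, so $M/(MV+M_0)=\ker(A\otimes Q\to A\otimes V)$. The minimal free resolution of $\Q$ over $A$ begins with $A\otimes Q\to A\otimes V\to A$. Therefore
\[
M/(VM+MV+M_0)=\Tor_3^A(\Q,\Q).
\]

Now consider the map $E\otimes Q\otimes E\to\Lambda\otimes R$ induced by $a\otimes q\otimes w\mapsto aw\otimes q$. It sends $M$ onto $Z'$. Indeed, any lift of an element of $Z'$ has its image in $E$ in the ideal generated by symmetric tensors. We can correct the lift by terms $a\otimes q\otimes w$ with $q$ symmetric, and these map to zero. The same map sends $VM+MV$ into $V\cdot Z'$, and $M_0$ to trivial syzygies. This proves the lemma.
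\end{proof}

From now on $F$ has characteristic zero. For a smooth affine variety $U$ over $\Q$ define $\Lambda$, $B$ and $Z(U)$ as above, using $\OO(U)^\times\otimes\Q$ and the symbols $[f]$ with $f,1-f\in\OO(U)^\times$. By a \emph{model in $F$} we mean a connected such $U$ with an embedding $\OO(U)\subset F$. Then $Z(F)$ is the direct limit of the modules $Z(U)$ over all models in $F$.

Write $H^j(U)=H^j(U(\C),\C)$. We will construct a map $\rho\colon Z_n(U)\to H^{n-2}(U)$. It is a version of Goncharov's regulator on the polylogarithmic complex \cite{Gon}. To make it multiplicative we use forms with an auxiliary variable $t$, a device that appears for instance in \cite{BW}.

For a unit $g$ with $u=\log|g|$, consider the closed form
\begin{equation}\label{EqXi}
\xi(g)=d\log g+d\bigl((t-1)u\bigr)=(t+1)\,\partial u+(t-1)\,\db u+u\,dt
\end{equation}
on $U(\C)\times[-1,1]$. It is additive in $g$, so $\xi$ extends to a homomorphism from $\Lambda$ to the algebra of closed forms. Let $D(f)=\operatorname{Im}\Li_2(f)+\arg(1-f)\log|f|$ be the Bloch--Wigner function. With $u=\log|f|$ and $v=\log|1-f|$ it satisfies $dD(f)=u\,d\arg(1-f)-v\,d\arg f$. Put
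\begin{equation}\label{EqH}
h(f)=\tfrac12(t^2-1)(u\,dv-v\,du)-iD(f)\,dt.
\end{equation}
The pullback of $h(f)$ to $t=\pm1$ vanishes. Since $\partial u\wedge\partial v=0$, we have
\[
\xi(s(f))=(t^2-1)\,du\wedge dv+dt\wedge\bigl(i\,dD(f)+t(u\,dv-v\,du)\bigr)=dh(f).
\]
For an element $z=\sum_j\lambda_j\otimes[f_j]\in\Lambda\otimes B$ of weight $n$, define
\[
\kappa(z)=\sum_j\xi(\lambda_j)\wedge h(f_j),\qquad \gamma(z)=\int_{[-1,1]}\kappa(z).
\]
In integrals along $[-1,1]$ the factor $dt$ is written first. Such integration anticommutes with $d$ on forms whose pullback to $t=\pm1$ vanishes. So $\gamma(z)$ is an $(n-2)$-form on $U(\C)$ with
\begin{equation}\label{EqDGamma}
d\gamma(z)=(-1)^{n+1}\int_{[-1,1]}\xi(\mu(z)).
\end{equation}
For $z\in Z_n(U)$ this form is closed, and we let $\rho(z)\in H^{n-2}(U)$ be its class.

\begin{lemma}\label{LemmaRho}
Let $U$ be a model in $F$ and let $z\in Z_n(U)$, where $n\geq 4$. If $T_n(F)=0$, then there is a model $U'$ in $F$ with $\OO(U)\subset\OO(U')$ on which
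\[
\rho(z)=\sum_j[d\log g_j]\cup\rho(z_j),\qquad g_j\in\OO(U')^\times,\quad z_j\in Z_{n-1}(U').
\]
\end{lemma}

\begin{proof}
For a unit $g$ and a syzygy $z'$ the form $\kappa(z')$ is closed, so
\[
\kappa(g\cdot z')=d\log g\wedge\kappa(z')+d\bigl((t-1)\log|g|\;\kappa(z')\bigr).
\]
Hence $\rho(g\cdot z')=-[d\log g]\cup\rho(z')$. We also have
\[
\kappa\bigl(s(f)\otimes[g]-s(g)\otimes[f]\bigr)=d\bigl(h(f)\wedge h(g)\bigr),
\]
so $\rho$ vanishes on trivial syzygies. It remains to choose a model on which the decomposition of $z$ given by Lemma~\ref{LemmaTor} is defined.
\end{proof}

We will rule out such decompositions by means of the Hodge filtration $\Fil^\bullet$, as is commonly done for higher Chow cycles, see for instance \cite{MS}. We need the following consequences of mixed Hodge theory \cite{Del} for smooth varieties.
\begin{enumerate}
\item[(H1)] We have $[d\log g]\in\Fil^1$, and the cup product maps $\Fil^p\otimes\Fil^q$ to $\Fil^{p+q}$. The residue along a smooth divisor maps $\Fil^p$ to $\Fil^{p-1}$.
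\item[(H2)] For a smooth compactification $\overline U$ we have $H^j(U)/\Fil^1=H^j(\overline U_\C,\OO)$. This group does not change when $U$ is replaced by a dense open subset. It vanishes for $j>0$ if the components of $U_\C$ are rational.
\item[(H3)] Let $U'\to U$ be a dominant morphism of connected smooth varieties over $\Q$. If the pullback of $\alpha\in H^j(U)$ lies in $\Fil^p$, then so does the restriction of $\alpha$ to some dense open subset of $U$.
\end{enumerate}
To prove (H3), spread out a closed point of the generic fiber to a locally closed subvariety $W\subset U'$ that is finite \'etale over a dense open $U_0\subset U$. The map $H^j(U_0)\to H^j(W)$ is an injective morphism of mixed Hodge structures, and such morphisms are strict for $\Fil^\bullet$.

\section{Proof of Theorem \ref{TheoremTor}}\label{SecProof}

Fix $m\geq 2$. On $G=(\PP^1\smallsetminus\{0,1,\infty\})^m$ consider the unit $P$ and the element $b\in\Lambda\otimes B$ of weight $m+1$ given by
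\[
P=\prod_{j=1}^m\frac{(1-x_j)^2}{x_j},\qquad
b=2\sum_{j=1}^m(-1)^j\,x_1\wedge\dots\wedge\widehat{x_j}\wedge\dots\wedge x_m\otimes[x_j].
\]
Expanding $P$ as a product, we get
\begin{equation}\label{EqMuB}
\mu(b)=P\wedge x_1\wedge\dots\wedge x_m.
\end{equation}
The only critical point of $P$ on $G$ is $(-1,\dots,-1)$, where $P=(-4)^m$. So for $|c|=1$ the hypersurface $Y_c=\{P=c\}\subset G(\C)$ is smooth. The form $\xi(P)$ vanishes on $Y_c\times[-1,1]$, hence the restriction of $\gamma(b)$ to $Y_c$ is closed by \eqref{EqDGamma}. The main step is the following statement.

\begin{proposition}\label{PropArc}
There is a nonempty open arc of the unit circle such that, for every $c$ in this arc, the class of $\gamma(b)$ in $H^{m-1}(Y_c,\C)$ does not lie in $\Fil^1$.
\end{proposition}

We first recall some facts about singular forms. Let $X$ be a smooth complex projective variety with a normal crossing divisor, given locally by $y_1\cdots y_k=0$. A form on the complement of the divisor is called \emph{logarithmic} if locally on $X$ it lies in the algebra generated by smooth forms and by $\log|y_j|$, $dy_j/y_j$, $d\bar y_j/\bar y_j$ for $j\leq k$. By a theorem of Burgos \cite{Bur}, the complex of logarithmic forms computes the cohomology of the complement, and its filtration by holomorphic degree induces the Hodge filtration.

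\begin{lemma}\label{LemmaStokes}
Let $r=\dim X$. Let $K$ be either $X$, or the set $\{|f|\leq1\}$ for a morphism $f\colon X\to\PP^1$ which along $|f|=1$ is a submersion on $X$ and on all strata of the divisor. If $\omega$ is a holomorphic $r$-form near $K$ and $\eta$ is a logarithmic $(r-1)$-form, then
\[
\int_Kd(\omega\wedge\eta)=\int_{\partial K}\omega\wedge\eta,
\]
and both integrals converge absolutely.
\end{lemma}

\begin{proof}
By a partition of unity we may work in one small chart. If it meets $\partial K$, we may take $f$ as one of the coordinates other than $y_1,\dots,y_k$. Multiplication by $\omega$ kills all terms containing some $dy_j$. So the product of $\omega$ with a logarithmic form has coefficients bounded by a constant times
\begin{equation}\label{EqBound}
\prod_{j\leq k}|y_j|^{-1}\,\bigl|\log|y_j|\bigr|^{e}
\end{equation}
for some $e$, and this function is integrable. Remove the sets $|y_j|<\varepsilon$ and apply the Stokes formula. On $|y_j|=\varepsilon$ we have $dy_j\wedge d\bar y_j=0$, so only the terms of $\eta$ without $d\bar y_j$ contribute there. Their contribution is $O(\varepsilon|\log\varepsilon|^e)$, which tends to zero.
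\end{proof}

\begin{proof}[Proof of Proposition~\ref{PropArc}]
\emph{Step 1: a compactification.} By repeatedly blowing up intersections of boundary components in $(\PP^1)^m$, we get a smooth projective $X\supset G_\C$ with normal crossing boundary on which $P$ extends to a morphism to $\PP^1$.

Near a boundary point of $(\PP^1)^m$, the function $P$ is a nonconstant Laurent monomial in suitable local equations of the boundary components. The blow-ups are given by invertible monomial substitutions. So in the resulting charts on $X$ the boundary is $y_1\cdots y_k=0$ and $P=y_1^{e_1}\cdots y_k^{e_k}$, with some $e_j\neq0$. At a point where $P\neq0,\infty$, every $y_j$ with $e_j\neq0$ is nonzero, and $P$ can replace one of them as a coordinate. Thus along $|P|=1$ the map $P$ is a submersion on all strata. In particular, for $|c|=1$ its fiber $X_c$ is a smooth compactification of $Y_c$ with normal crossing boundary.

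The form
\[
\Omega=d\log x_1\wedge\dots\wedge d\log x_m
\]
is holomorphic on $X\smallsetminus P^{-1}(\infty)$. Indeed, $(1-x)^2/x$ has poles at $0$ and $\infty$. So if $P$ has no pole along a boundary component, then some $x_j-1$ vanishes along it. But $\Omega$ is the product of $(x_j-1)/x_j$ and a wedge of logarithmic differentials of units, and such a wedge has at most a simple pole. Writing $\Omega=d\log P\wedge\omega_c$ along $X_c$, we obtain a holomorphic $(m-1)$-form $\omega_c$ on $X_c$.

\emph{Step 2: a pairing.} The function $D$ is logarithmic on $\PP^1$ with respect to $\{0,1,\infty\}$. At $0$ this is clear from its definition, and at the other two points it follows from $D(1-x)=D(1/x)=-D(x)$. Hence $\gamma=\gamma(b)$ is a logarithmic form on $X$, and it restricts to a logarithmic form on $X_c$. For $|c|=1$ put
\[
\varphi(c)=\int_{Y_c}\omega_c\wedge\gamma.
\]
In charts where $P$ is a coordinate, the bound \eqref{EqBound} is uniform in $c$. So $\varphi$ is continuous.

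Suppose that the class of $\gamma$ on $Y_c$ lies in $\Fil^1$. By the theorem of Burgos, $\gamma|_{Y_c}=\eta_1+d\eta_2$ for logarithmic forms $\eta_1,\eta_2$, where $\eta_1$ has no component of type $(0,m-1)$. Then $\omega_c\wedge\eta_1=0$, and Lemma~\ref{LemmaStokes} gives $\varphi(c)=0$. It is therefore enough to show that the average of $\varphi$ over the circle is nonzero.

\emph{Step 3: the average.} Let $K=\{|P|\leq1\}\subset X$. By Fubini's theorem and Lemma~\ref{LemmaStokes},
\begin{equation}\label{EqAverage}
i\int_0^{2\pi}\varphi(e^{i\theta})\,d\theta=\pm\int_{\partial K}\Omega\wedge\gamma=\pm\int_K\Omega\wedge d\gamma.
\end{equation}
Only the component of $d\gamma$ of type $(0,m)$ matters here. Put $L=\log|P|$, $u_j=\log|x_j|$, and
\[
\Theta=\db u_1\wedge\dots\wedge\db u_m=2^{-m}\,\overline\Omega,\qquad
\alpha=\sum_{j=1}^m(-1)^{j-1}u_j\;\db u_1\wedge\dots\wedge\widehat{\db u_j}\wedge\dots\wedge\db u_m.
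\]
Then $\db\alpha=m\Theta$. By \eqref{EqXi}, \eqref{EqDGamma} and \eqref{EqMuB},
\[
(d\gamma)^{0,m}=C\bigl(L\Theta-\db L\wedge\alpha\bigr)=C\bigl((m+1)L\Theta-\db(L\alpha)\bigr),
\qquad C=\pm\int_{-1}^1(t-1)^m\,dt\neq0.
\]
The logarithmic form $L\alpha$ vanishes on $\partial K$. By Lemma~\ref{LemmaStokes}, the term $\db(L\alpha)$ contributes nothing to \eqref{EqAverage}. So the average of $\varphi$ is a nonzero constant times
\[
\int_{|P|\leq1}\log|P|\;\Omega\wedge\overline\Omega.
\]
This integral is nonzero, because $\Omega\wedge\overline\Omega$ is a constant multiple of a volume form on $G(\C)$ and $\log|P|$ is negative on the nonempty open set $|P|<1$.
\end{proof}

Choose a root of unity $\zeta$ in the arc of Proposition~\ref{PropArc}, and $N\geq1$ with $\zeta^N=1$. The hypersurface $Y=\{P^N=1\}\subset G$ is smooth and defined over $\Q$, and $Y(\C)$ is the disjoint union of the $Y_c$ with $c^N=1$. On $Y$ the unit $P$ is torsion. So by \eqref{EqMuB} the element $b$ restricts to a syzygy $b_Y\in Z_{m+1}(Y)$, and
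\begin{equation}\label{EqNotF1}
\rho(b_Y)\notin\Fil^1H^{m-1}(Y).
\end{equation}
On the complement $U=G\smallsetminus Y$ consider the element
\[
z=N\,(1-P^N)\wedge b+x_1\wedge\dots\wedge x_m\otimes[P^N].
\]
It lies in $Z_{m+2}(U)$ by \eqref{EqMuB}. For $m=2$ this is the syzygy from the introduction.

\begin{lemma}\label{LemmaResidue}
The residue of $\rho(z)\in H^m(U)$ along $Y$ is a nonzero multiple of $\rho(b_Y)$. There is no dense open subset of $U$ on which $\rho(z)$ lies in $\Fil^2$.
\end{lemma}

\begin{proof}
Let $\sigma$ be a smooth singular $(m-1)$-cycle in $Y(\C)$. The function $f=1-P^N$ is a submersion near $Y$. Trivializing it near the support of $\sigma$, we get tubes $\sigma_\varepsilon=\sigma\times\{f=\varepsilon e^{i\theta}\}$ for small $\varepsilon$. The integral of
\[
\kappa(z)=N\,\xi(f)\wedge\kappa(b)+\xi(x_1\wedge\dots\wedge x_m)\wedge h(1-f)
\]
over $\sigma_\varepsilon\times[-1,1]$ does not depend on $\varepsilon$. On this set $\xi(f)=i\,d\theta+\log\varepsilon\,dt$. By \eqref{EqH}, the coefficients of $d\theta$ and $dt$ in $h(1-f)$ are $O(\varepsilon|\log\varepsilon|)$. The forms $\kappa(b)$ and $\xi(x_j)$ are smooth across $Y$, so they are bounded, and their terms containing $d\theta$ are $O(\varepsilon)$. Letting $\varepsilon\to0$, we find
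\[
\int_{\sigma_\varepsilon}\gamma(z)=\pm2\pi iN\int_\sigma\gamma(b),
\]
which is the first claim.

Any dense open subset of $U$ has the form $W\smallsetminus Y$, with $W\subset G$ open and $W\cap Y$ dense in $Y$. If $\rho(z)$ were in $\Fil^2$ on it, then by (H1) the class $\rho(b_Y)$ would be in $\Fil^1$ on $W\cap Y$. By (H2) this contradicts \eqref{EqNotF1}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{TheoremTor}]
(a) Suppose that $T_n(F)=0$. If $F$ is algebraically closed, take $m=n-1$. By \eqref{EqNotF1}, there is a connected component $Y'$ of $Y$ over $\Q$ on which $\rho(b_Y)\notin\Fil^1$. Since $\dim Y'=n-2\leq\trdeg F$, we can make $Y'$ a model in $F$. By Lemma~\ref{LemmaRho} and (H1), the pullback of $\rho(b_Y)$ to some model dominating $Y'$ lies in $\Fil^1$. This contradicts (H3) and (H2).

If $F$ is purely transcendental over an algebraic extension of $\Q$, take $m=n-2$. Choosing $m$ algebraically independent elements of $F$ makes $U$ a model in $F$. By Lemma~\ref{LemmaRho}, on some model $U'$ dominating $U$ we have
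\begin{equation}\label{EqDecomposition}
\rho(z)=\sum_j[d\log g_j]\cup\rho(z_j),\qquad z_j\in Z_{m+1}(U').
\end{equation}
After enlarging $\OO(U')$ we may assume that the function field of $U'$ is purely transcendental over a number field. Then $H^{m-1}(U')=\Fil^1$ by (H2), and so $\rho(z)\in\Fil^2$ on $U'$. This contradicts (H3) and Lemma~\ref{LemmaResidue}.

(b) Suppose that $T_n(F)=T_{n+1}(F)=0$. Take $m=n-1$ and make $U$ a model in $F$ as before. Since $T_{m+2}(F)=0$, we again have \eqref{EqDecomposition}. Since $T_{m+1}(F)=0$, we can apply Lemma~\ref{LemmaRho} to each $z_j$. After enlarging $\OO(U')$, this gives $\rho(z_j)\in\Fil^1$. So $\rho(z)\in\Fil^2$ on $U'$, and we reach the same contradiction.
\end{proof}

\section{Finitely generated fields and general linear groups}\label{SecEnd}

\begin{proof}[Proof of Theorem~\ref{TheoremMain}]
Theorem~\ref{TheoremTor} with $n=4$ covers every case except that of a finitely generated field $F$ of transcendence degree two. Suppose that $T_4(F)=0$ for such a field. We use the notation of \S\ref{SecProof} with $m=2$, and fix an embedding $\Q(x_1,x_2)\subset F$.

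The equation $P=c$ is quadratic in $x_2$, with discriminant $c\,x_1\bigl(4(1-x_1)^2+cx_1\bigr)$ up to squares. So for $c\neq0,16$ it defines a double cover of the $x_1$-line branched at $0,\infty,a,a^{-1}$, where $a+a^{-1}=2-c/4$. Thus the general fiber $X_c$, and each $X_c$ with $|c|=1$, is a curve of genus one. Its $j$-invariant is a nonconstant function of $c$.

Fix a smooth complex projective surface $S$, birational to a complex component of a variety with function field $F$, such that the induced map $\pi\colon S\to X$ is a morphism. Let $\zeta$ be any root of unity in the arc of Proposition~\ref{PropArc}, and let $z$ be the corresponding syzygy. Let $\Gamma$ be the normalization of an irreducible curve in $S$ that maps onto $X_\zeta$.

Equation \eqref{EqDecomposition} holds on a dense open subset of $S$. By (H2), each $\rho(z_j)$ is congruent modulo $\Fil^1$ to a class in $H^1(S,\C)$. Hence, modulo $\Fil^1$, the residue of $\pi^*\rho(z)$ along $\Gamma$ lies in the image of $H^1(S,\OO)\to H^1(\Gamma,\OO)$. On the other hand, this residue equals the ramification index times the pullback of the residue of $\rho(z)$ along $Y_\zeta$. By Lemma~\ref{LemmaResidue} and Proposition~\ref{PropArc}, it spans the line $\pi^*H^1(X_\zeta,\OO)$. Taking complex conjugates, we see that the form $\pi^*\omega_\zeta$ on $\Gamma$ is the restriction of a holomorphic $1$-form on $S$.

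Let $S\to\Sigma\to\PP^1$ be the Stein factorization of $P\circ\pi$. Over a dense open subset of $\Sigma$, each fiber $\Gamma$ is a smooth connected curve mapping onto some $X_c$, and the forms $\pi^*\omega_c$ give an algebraic section of the Hodge bundle. The set where this section lies in the image of $H^0(S,\Omega^1_S)$ is constructible. We have shown that it is infinite, so its complement is finite.

At each point of this set, the irreducible Hodge structure $\pi^*H^1(X_c,\Q)$ meets the image of $H^1(S,\Q)$ in $H^1(\Gamma,\Q)$ nontrivially, and so is contained in it. Therefore, for all but finitely many $c\in\C$, the curve $X_c$ is isogenous to a factor of the Albanese variety of $S$. This leaves only countably many values for $j(X_c)$, a contradiction.
\end{proof}

For an infinite field $F$, block sum of matrices makes
\[
\mathcal{M}(F)=\bigoplus_{n}H_{n+1}\bigl(\GL_n(F),\GL_{n-1}(F);\Q\bigr)
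\]
a module over $A=K^M_\bullet(F)_\Q$, graded by $n$. By \cite[Theorem D]{GKRW}, there is a map from the Harrison homology group $\Harr_3(A)$ to $\Q\otimes_A\mathcal{M}(F)$ that is an isomorphism in weights $n\geq5$. So a positive answer to Question~\ref{QuestionKoszul} would imply that $\mathcal{M}(F)$ is generated in weights at most four. Theorem~\ref{TheoremTor} shows that no such bound exists.

\begin{corollary}
Let $F$ be a field of characteristic zero and of infinite transcendence degree. Then the $K^M_\bullet(F)_\Q$-module $\mathcal{M}(F)$ is not generated in bounded weight. If $F$ is also algebraically closed, for example if $F=\C$, then $\mathcal{M}(F)$ needs generators in every weight $n\geq5$.
\end{corollary}

\begin{proof}
With rational coefficients, $\Tor^A(\Q,\Q)$ is the free graded-commutative algebra on the Harrison homology of $A$. Since $A$ is quadratic, $\Harr_1(A)$ and $\Harr_2(A)$ lie in weights one and two. So the decomposable part of $\Tor_3^A(\Q,\Q)$ has weight three, and for $n\geq4$ the weight $n$ part of $\Harr_3(A)$ is $T_n(F)$. Now apply Theorem~\ref{TheoremTor}.
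\end{proof}

For $m=2$ and $P=1$ the syzygy $b_Y$ is not new. Up to a change of variables and a scalar, it is the cocycle on an elliptic curve of conductor $15$ that Lal\'in \cite{Lal} and Brunault \cite{Bru} used to study the Mahler measure of $(1+x)(1+y)+z$, following ideas of Maillot, Boyd and Rodriguez Villegas. The averaging in Proposition~\ref{PropArc} allows us to work in all dimensions without evaluating any individual regulator.

\end{document}
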